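\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title{The Complexity of Separability Testing at Constant Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deciding whether a mixed state on $\C^d\otimes\C^d$ is separable or entangled is a basic problem in quantum information. It is NP-hard when entangled inputs may be as close as $1/\poly(d)$ to the separable states. We study the case in which they are promised to be at constant distance. Linear optimization over separable states is known to be hard at constant accuracy, but the reductions from optimization to membership lose a polynomial factor in accuracy. They leave open whether the membership problem with a constant gap can be solved in polynomial time.

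We show that it cannot, assuming the Exponential Time Hypothesis. For every $\delta>0$, distinguishing separable states from states at trace distance $1-\delta$ from all separable states requires time $d^{(\log d)^{1-o(1)}}$. The bound also holds in the one-way LOCC distance, where it shows that the algorithm of Brand\~ao, Christandl and Yard is essentially optimal. We then consider five standard entanglement measures, including entanglement of formation and squashed entanglement. Each ranges between $0$ and $\log d$, and we show that none can be approximated in polynomial time to within an additive $(\log d)^{1-\epsilon}$.
\end{abstract}

\section{Introduction}

How hard is it to recognize entanglement, if we are promised that a state is either not entangled at all or very entangled? A density matrix $\rho$ on $\C^d\otimes\C^d$ is \emph{separable} if it is a convex combination of product states $\alpha\otimes\beta$, and is \emph{entangled} otherwise. In the \emph{$\epsilon$-Separability} problem we are given the entries of $\rho$, and must decide whether $\rho$ is separable or is at distance at least $\epsilon$ from every separable state. This is the weak membership problem for the convex set of separable states.

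The distance is defined by the measurements that are allowed. A \emph{test} is an operator $M$ with $0\preceq M\preceq I$, and it accepts $\rho$ with probability $\tr(M\rho)$. A test is \emph{local} if it measures the two halves of the state separately and then applies a Boolean function to the two outcomes. It is \emph{one-way LOCC} if the second measurement may depend on the outcome of the first. Maximizing $|\tr M(\rho-\sigma)|$ over local tests, one-way LOCC tests and all tests gives the local, one-way LOCC and trace distances. Each is at most the next, and the trace distance is at most $1$.

The problem is well understood when $\epsilon$ is very small. Gurvits~\cite{Gur} showed that it is NP-hard for exponentially small $\epsilon$, and Gharibian~\cite{Gha} extended this to $\epsilon=1/\poly(d)$. The case of constant $\epsilon$ is the one relevant to experiments, since a state prepared in a laboratory is known only approximately. Here Brand\~ao, Christandl and Yard~\cite{BCY} gave an algorithm for the one-way LOCC distance that runs in time $d^{O(\log d)}$. For the trace distance, the recent algorithm of Jeronimo, Wu and Xu~\cite{JWX} runs in time $\exp(\widetilde O(\sqrt d))$. To our knowledge, no superpolynomial lower bound was known at constant $\epsilon$ for any of the three distances.

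Such a bound is known for the dual problem. Harrow and Montanaro~\cite{HM} proved that, under the Exponential Time Hypothesis (ETH), the maximum of $\tr(M\sigma)$ over separable $\sigma$ cannot be approximated to within a constant in polynomial time. This carries over to membership through the equivalence of optimization and membership~\cite{GLS}, but only for an oracle that describes some \emph{convex} set to accuracy $1/\poly(d)$. It therefore rules out efficient convex relaxations of the separable states. It does not rule out an efficient algorithm for $\epsilon$-Separability, which may answer arbitrarily inside the gap and need not accept a convex set.

\paragraph*{Our Contribution.}
Our first result settles whether the problem is in P, for every constant gap.

\begin{theorem}\label{thm:main}
Assume ETH. There is a constant $b$ such that for every fixed $\delta>0$, no algorithm running in time $d^{O(\log d/(\log\log d)^b)}$ can distinguish the following two kinds of states $\rho$ on $\C^d\otimes\C^d$:
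\begin{enumerate}
\item $\rho$ is separable;
\item some local test $M$ satisfies $\tr(M\rho)-\tr(M\sigma)\ge1-\delta$ for every separable $\sigma$.
\end{enumerate}
\end{theorem}

The gap in Theorem~\ref{thm:main} is almost the largest possible, and it is witnessed in the weakest of the three distances. Together with the algorithm of~\cite{BCY}, this determines the complexity in two of them.

\begin{corollary}
Assume ETH and fix $0<\epsilon<1$. Then $\epsilon$-Separability is not in P in the trace, one-way LOCC or local distance. In the last two, the running time $d^{O(\log d)}$ is optimal up to a factor $\poly(\log\log d)$ in the exponent.
\end{corollary}

We next ask whether the problem becomes easy if the entangled inputs contain a large \emph{amount} of entanglement. We consider the entanglement of formation $E_F$, the entanglement cost $E_C$, the relative entropy of entanglement $E_R$, its regularization $E_R^\infty$, and the squashed entanglement $E_{sq}$. All five vanish on separable states and are at most $\log d$. Huang~\cite{Hua} showed that they are NP-hard to compute to inverse polynomial accuracy. We obtain hardness for an error that is nearly as large as their whole range.

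\begin{theorem}\label{thm:measures}
Assume ETH and fix $0<\epsilon'<\epsilon<1$. No algorithm running in time $\exp(O((\log d)^{1+\epsilon'}))$ can distinguish separable states on $\C^d\otimes\C^d$ from states for which each of $E_F$, $E_C$, $E_R$, $E_R^\infty$ and $E_{sq}$ is at least $(\log d)^{1-\epsilon}$.
\end{theorem}

Our approach has a parallel in the work of Bhaskar and Kumar~\cite{BK} on extending a partial function to a coverage function, which is also a membership problem for a convex set with many generators. Besides using the equivalence of validity and membership, they give a direct reduction from fractional colouring. They write down values that a fractional colouring would induce, \emph{whichever colouring it is}, and show that these values confine every extension to the independent sets of the graph. No optimization oracle is involved, and so no accuracy is lost.

Our reduction for separability is also direct. The entries of our density matrix form a partial list of moments of a distribution on the solutions of a constraint system, and a separable decomposition plays the role of the extension. Two things are needed. We must write down the moments without knowing a solution, and for this we give the constraint system a zero-knowledge property. We must also show that any nearby separable state yields an approximate solution, and for this we analyse a local test whose soundness error is exponentially small.

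\paragraph*{Related Work.}
The closest results concern optimization over separable states. Aaronson et al.~\cite{ABDFS} verify 3SAT with $\widetilde O(\sqrt n)$ unentangled proofs of logarithmic size, and Harrow and Montanaro~\cite{HM} reduce the number of proofs to two. Chen and Drucker~\cite{CD} remove the need for entangled measurements, and Natarajan and Zhang~\cite{NZ} do so with two proofs, which gives the analogue of Theorem~\ref{thm:main} for optimization. We use the proof states and the Fourier-basis uniformity check of~\cite{CD,NZ}. In all of these works the reduction outputs a test, while the separable state that passes it encodes a satisfying assignment and is not available to the reduction.

Harrow, Natarajan and Wu~\cite{HNW} prove unconditional lower bounds for semidefinite relaxations of the separable states. Gutoski et al.~\cite{GHMW} study states that are described by circuits. There the dimension is exponential in the input length, so hardness does not exclude running time $\poly(d)$.

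Zero knowledge was used for hardness of approximation by Feige and Kilian~\cite{FK}, and for hardness of a membership problem, the consistency of local density matrices, by Broadbent and Grilo~\cite{BG}. Zero-knowledge two-prover proofs and PCPs are constructed in~\cite{DFKNS,KPT,GOS,PF}. We need only a weak form of this property, and give a short construction based on Kilian's randomized tableaux~\cite{Kil}. Finally, Lemma~\ref{lem:birthday} is a version of the birthday repetition theorem of Aaronson, Impagliazzo and Moshkovitz~\cite{AIM} and Manurangsi and Raghavendra~\cite{MR}. We include a proof of the form that we use.

\section{Preliminaries}

Logarithms are to base $2$. The states produced by our reduction have rational entries of $O(\log d)$ bits, so their description has length $\poly(d)$. For a finite set $X$, we write $\ket{+_X}=|X|^{-1/2}\sum_{x\in X}\ket{x}$. We use the Chernoff bound in the form that a binomial variable with mean $\mu$ is below $\mu/2$ with probability at most $e^{-\mu/8}$.

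ETH states that 3SAT on $N$ variables cannot be solved in time $2^{o(N)}$. The sparsification lemma, Dinur's quasilinear PCP theorem and the standard reduction to bounded occurrence give the following.

\begin{theorem}[\cite{IPZ,Din,PY}]\label{thm:pcp}
There are constants $\gamma>0$, $\Delta_0$ and $\kappa$ such that, assuming ETH, the following problem \emph{Gap-3SAT} cannot be solved in time $2^{O(n/\log^\kappa n)}$. The input is a 3CNF formula with $n$ clauses, in which each variable occurs in at most $\Delta_0$ clauses. In a yes-instance the formula is satisfiable. In a no-instance every assignment falsifies at least $\gamma n$ clauses.
\end{theorem}

In a \emph{game}, a referee draws a pair of questions and sends one to Alice and one to Bob. They answer without communicating, and win if a given predicate of the questions and answers holds. The \emph{value} is the largest winning probability. Private or shared randomness does not increase it. In the $k$-fold \emph{parallel repetition} they receive $k$ independent pairs of questions and must win on all of them.

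\begin{theorem}[\cite{Raz}]\label{thm:raz}
For every $\gamma'>0$ and $s$ there is $c_0>0$ with the following property. If a game has value at most $1-\gamma'$ and answer sets of size at most $s$, then its $k$-fold parallel repetition has value at most $e^{-c_0k}$.
\end{theorem}

\section{Separability at Constant Distance}

Both of our theorems follow from one reduction, with different choices of a parameter $R$.

\begin{lemma}\label{lem:reduction}
Fix $1/2<\theta<1$. There are constants $c,C>0$ and an algorithm that takes an instance of Gap-3SAT with $n$ clauses, for $n$ sufficiently large, and an integer $R$ with $\sqrt n\le R\le n^\theta$. In time $2^{O(R\log n)}$ it either correctly reports that the formula is unsatisfiable, or outputs a state $\rho$ on $\C^d\otimes\C^d$, where $\log d=\Theta(R\log n)$, such that:
\begin{enumerate}
\item for a yes-instance, $\rho$ is separable;
\item for a no-instance, some local test $M$ has $\tr(M\rho)\ge1-3/\sqrt n$, while $\tr(M\sigma)\le Ce^{-cR^2/n}$ for every separable $\sigma$.
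\end{enumerate}
\end{lemma}

We first outline the proof. The construction has the steps
\[
\text{Gap-3SAT}\;\longrightarrow\;\text{cell game}\;\longrightarrow\;\text{moments of a random solution}\;\longrightarrow\;\rho .
\]
The analysis of no-instances runs in the other direction. A separable state that passes the test gives a strategy for a \emph{list game}, in which each player receives many independent questions. This in turn gives a strategy for the parallel repetition of the cell game.

Throughout the section we set
\[
t=\lceil 2/(1-\theta)\rceil,\qquad g=16t\Delta_0+1 ,
\]
and all implicit constants may depend on $\theta$.

\paragraph*{The cell game.}
Let the variables of the formula take values in $\F_5$, with $0$ for false and $1$ for true. For each clause, write down the affine forms $x-2$, $x-3$ and $x-4$ for each of its variables $x$. Also write down the sum of its literals, reading $\neg x$ as $1-x$. These forms are all nonzero exactly when the variables of the clause have Boolean values that satisfy it.

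Let $\mcE$ be the resulting list of forms, with repetitions kept. Then $n\le|\mcE|\le10n$, each form involves at most three variables, and each variable is involved in at most $4\Delta_0$ forms. An assignment $\xi$ of values in $\F_5$ is \emph{valid} for a list of forms if none of them vanishes at $\xi$. For a yes-instance, $\mcE$ has a valid assignment. For a no-instance, at least $\gamma n$ forms vanish at every $\xi$. Indeed, replace the non-Boolean values of $\xi$ by $0$; every clause falsified by the result has a form that vanishes at $\xi$.

We now replace each condition $e(\xi)\neq0$ by a $g\times g$ table of equations. All \emph{unknowns} below range over $\F_5$. Each variable $x$ has $g$ unknowns $x_1,\dots,x_g$, called its \emph{shares}. Each form $e=\lambda_0+\sum_x\lambda_xx$ has its own unknowns
\[
s_i\ \ (1\le i\le g),\qquad r_{i,j}\ \ (1\le i,j\le g),\qquad y_{i,j}\ \ (1\le i<g,\ 1\le j\le g).
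\]
For this form we also use the abbreviations
\[
y_{0,j}=\lambda_0\mathbf 1[j=1]+\sum_x\lambda_xx_j,\qquad y_{g,j}=\mathbf 1[j=1],\qquad r_{i,0}=r_{i,g}.
\]
The \emph{cell} of $e$ in row $i$ and column $j$, for $1\le i,j\le g$, is the equation
\begin{equation}\label{eq:cell}
y_{i,j}=s_i\,y_{i-1,j}+r_{i,j}-r_{i,j-1}.
\end{equation}
Put $\xi(x)=\sum_jx_j$. Summing~\eqref{eq:cell} over $j$ cancels the $r_{i,j}$. Hence, if all cells of $e$ hold, then
\begin{equation}\label{eq:rows}
\sum_jy_{i,j}=s_i\cdots s_1\,e(\xi)\quad\text{for all }i,\qquad\text{and so}\qquad s_g\cdots s_1\,e(\xi)=1 .
\end{equation}
In particular $e(\xi)\ne0$. Conversely, fix any shares with $e(\xi)\neq0$. To satisfy the cells of $e$, we may choose any $s_i$ and $y_{i,j}$ that obey~\eqref{eq:rows} and any values $r_{i,g}$, and the remaining $r_{i,j}$ are then determined. Thus the table of $e$ has exactly
\begin{equation}\label{eq:count}
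4^{g-1}\cdot5^{(g-1)^2}\cdot5^{g}
\end{equation}
completions, whatever the shares are. A \emph{solution over $\xi$} is an assignment to the unknowns that satisfies all cells and in which the shares of each $x$ sum to $\xi(x)$.

Let $Q$ be the set of all cells, so $|Q|=g^2|\mcE|=\Theta(n)$. A cell contains at most seven unknowns. We list their values in a fixed order and pad with zeros to obtain an element of $A=\F_5^7$. For a solution $z$, let $z(q)\in A$ be the list of its values on the cell $q$. Two pairs $(q,a),(q',a')\in Q\times A$ are \emph{compatible} if $a$ satisfies $q$, $a'$ satisfies $q'$, and they agree on the unknowns common to $q$ and $q'$.

Let $E\subseteq Q\times Q$ consist of the pairs of cells that have a common unknown. This relation is symmetric and contains the diagonal. An unknown lies in at most $g$ cells, so a cell has at most $\Delta=7g$ neighbours in $E$. In the \emph{cell game}, the questions are a uniformly random pair in $E$, the answers lie in $A$, and the players win if their question--answer pairs are compatible.

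\begin{lemma}\label{lem:cell}
For a no-instance, the cell game has value at most $1-\gamma/(70g^3)$.
\end{lemma}
\begin{proof}
Fix deterministic strategies. For each unknown, designate one cell that contains it, and give the unknown the value that Bob gives it in that cell. At least $\gamma n$ forms vanish at the resulting $\xi$, so by~\eqref{eq:rows} this assignment violates at least $\gamma n$ cells. Let $q$ be a violated cell. If Alice's answer violates $q$, the players lose on $(q,q)$. Otherwise her answer differs from the assignment at some unknown, and they lose on $(q,q')$, where $q'$ is the designated cell of that unknown. So they lose on at least $\gamma n$ pairs, out of $|E|\le70g^3n$.
\end{proof}

\paragraph*{Computing marginals without a solution.}
Call a set $S\subseteq Q$ \emph{light} if it contains at most $4t$ cells of each form. A light set may meet the tables of very many forms. The next lemma shows that it still reveals nothing about $\xi$.

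\begin{lemma}\label{lem:zk}
Given a light set $S$, in time $2^{O(|S|)}\poly(n)$ we can either determine that $\mcE$ has no valid assignment, or compute a distribution $\nu_S$ with the following property. For every $\xi$ that is valid for $\mcE$, if $z$ is a uniformly random solution over $\xi$, then $(z(q))_{q\in S}$ has distribution $\nu_S$.
\end{lemma}
\begin{proof}
Let $\mcE_S$ be the forms that have a cell in $S$. Consider the subsystem consisting of their tables and the shares of their variables. It has $O(|S|)$ unknowns. By~\eqref{eq:count}, every solution of the subsystem over $\xi$ has the same number of extensions to a full solution over $\xi$. So the restriction of $z$ is a uniformly random solution of the subsystem over $\xi$.

We claim that the distribution of $(z(q))_{q\in S}$ is the same for any two assignments $\xi,\xi'$ that are valid for $\mcE_S$. For each $e\in\mcE_S$, choose a row $i_e$ of its table that has no cell in $S$. For each variable $x$, choose a column $j_x$ that has no cell in $S$ in the table of any form involving $x$. Both choices are possible, because $g>4t\cdot4\Delta_0$. We transform a solution of the subsystem over $\xi$ as follows.
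\begin{enumerate}
\item For each variable $x$, add $\xi'(x)-\xi(x)$ to the share $x_{j_x}$.
\item In the table of each $e$, let $\delta_j$ be the resulting change in $y_{0,j}$. Add $s_i\cdots s_1\delta_j$ to $y_{i,j}$ for all $1\le i<i_e$ and all $j$.
\item Multiply $s_{i_e}$ by $e(\xi)/e(\xi')$. Keep $r_{i_e,g}$, and solve the cells of row $i_e$ for the other $r_{i_e,j}$.
\end{enumerate}
Step 2 restores the cells in the rows $i<i_e$, and the rows $i>i_e$ are not affected. After step 2, the sum $\sum_jy_{i_e-1,j}$ has been multiplied by $e(\xi')/e(\xi)$. So the new value of $s_{i_e}$ gives $\sum_jy_{i_e,j}=s_{i_e}\sum_jy_{i_e-1,j}$ again, and step 3 has a unique solution. We obtain a solution over $\xi'$. Exchanging $\xi$ and $\xi'$ gives the inverse map, so the transformation is a bijection.

Note that $\delta_j=0$ unless $j=j_x$ for a variable $x$ of $e$. Hence every unknown changed in steps 1 and 2 occurs only in the chosen columns, and every unknown changed in step 3 occurs only in a chosen row. None of them occurs in a cell of $S$. This proves the claim.

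The algorithm searches exhaustively for an assignment $\xi'$ that is valid for $\mcE_S$. If there is none, then $\mcE$ has none. Otherwise it computes $\nu_S$ by enumerating the solutions of the subsystem over $\xi'$.
\end{proof}

\paragraph*{The state.}
A \emph{register} is a copy of $\C^Q\otimes\C^A$. Alice and Bob each hold $R$ registers, so $d=(|Q||A|)^R$. Let $\mcT\subseteq Q^R$ be the set of tuples in which at most $t$ entries are cells of any one form. All forms have equally many cells, so the fraction of tuples outside $\mcT$ is at most
\begin{equation}\label{eq:spread}
|\mcE|\binom{R}{t+1}|\mcE|^{-(t+1)}\le R\,(R/n)^t\le n^{1-(1-\theta)t}\le 1/n .
\end{equation}

Suppose that $\xi$ is valid for $\mcE$. For a solution $z$ over $\xi$ and a tuple $\mathbf q\in Q^R$, write $z(\mathbf q)=(z(q_1),\dots,z(q_R))$. Define
\[
\ket{\psi_z}=\frac1{\sqrt{|\mcT|}}\sum_{\mathbf q\in\mcT}\ket{\mathbf q,z(\mathbf q)},
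\qquad
\rho^\xi=\E_z\big[\proj{\psi_z}\otimes\proj{\psi_z}\big],
\]
where $z$ is uniform. The state $\rho^\xi$ is separable by definition. Its entries are
\begin{equation}\label{eq:entries}
\bra{\mathbf q^1,\mathbf a^1;\mathbf q^2,\mathbf a^2}\,\rho^\xi\,\ket{\mathbf q^3,\mathbf a^3;\mathbf q^4,\mathbf a^4}
=\frac{\Pr_z[z(\mathbf q^l)=\mathbf a^l\text{ for }l=1,2,3,4]}{|\mcT|^2}
\end{equation}
if all four tuples $\mathbf q^l$ lie in $\mcT$, and are zero otherwise. The cells in four tuples from $\mcT$ form a light set of size at most $4R$. By Lemma~\ref{lem:zk}, the right side of~\eqref{eq:entries} therefore does not depend on $\xi$, and it can be computed without knowing a valid assignment.

\paragraph*{The test.}
On one register, consider the three orthogonal projections
\[
\Pi_{\rm good}=\proj{+_Q}\otimes\proj{+_A},\quad
\Pi_{\rm bad}=(I-\proj{+_Q})\otimes\proj{+_A},\quad
\Pi_{\rm blank}=I\otimes(I-\proj{+_A}).
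\]
Each player measures each register independently, as follows. With probability $1/2$ the player uses these projections, and the outcome is \emph{good}, \emph{bad} or \emph{blank}. With probability $1/2$ the player uses the standard basis, and the outcome is a pair $(q,a)$. Let $R_0=\lceil R/(4|A|)\rceil$. The test $M$ accepts if
\begin{enumerate}
\item neither player has a bad outcome,
\item each player has at least $R_0$ good outcomes, and
\item every pair obtained by Alice is compatible with every pair obtained by Bob.
\end{enumerate}
This test is local. Its matrix is rational and can be computed in time $\poly(d)$.

\begin{lemma}\label{lem:complete}
If $\xi$ is valid for $\mcE$ and $n$ is sufficiently large, then $\tr(M\rho^\xi)\ge1-3/\sqrt n$.
\end{lemma}
\begin{proof}
Fix a solution $z$ and let $\ket{\phi_z}=|Q|^{-1/2}\sum_q\ket{q,z(q)}$. Suppose first that every register is in the state $\ket{\phi_z}$. Since $(I\otimes\bra{+_A})\ket{\phi_z}=|A|^{-1/2}\ket{+_Q}$, no outcome is bad, and each outcome is good independently with probability $1/(2|A|)$. All pairs have the form $(q,z(q))$ and are compatible. So the test rejects with probability at most $2e^{-R/(16|A|)}$, which is at most $1/\sqrt n$ for large $n$.

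By~\eqref{eq:spread}, the squared inner product of $\ket{\psi_z}$ and $\ket{\phi_z}^{\otimes R}$ is at least $1-1/n$. Their trace distance is thus at most $1/\sqrt n$. Replacing one by the other for both players lowers the acceptance probability by at most $2/\sqrt n$. Averaging over $z$ completes the proof.
\end{proof}

\paragraph*{From separable states to strategies.}
In the \emph{list game} of length $m$, Alice and Bob receive independent uniformly random lists $u,v\in Q^m$. They answer with $a,a'\in A^m$, and win if $(u_i,a_i)$ and $(v_j,a'_j)$ are compatible for all $i$ and $j$. Let $\omega_m$ be its value.

In the test, unlike in the list game, the state itself determines which cells are seen. A dishonest state might show only cells from a satisfiable part of the system. The next lemma shows that this does not help, because good outcomes force uniformly random cells to appear as well.

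\begin{lemma}\label{lem:sound}
Let $m=\lfloor R_0/6\rfloor$. Every separable state $\sigma$ satisfies $\tr(M\sigma)\le\omega_m+2e^{-R_0/24}$.
\end{lemma}
\begin{proof}
By linearity we may assume that $\sigma=\alpha\otimes\beta$. The outcome sequences of the two players are then independent. Let Alice measure her registers in order. Given a sequence of earlier outcomes, let $\tau$ be the conditional state of the next register. If that sequence has probability zero, let $\tau$ be an arbitrary state. Define
\[
\tau_+=(I\otimes\bra{+_A})\,\tau\,(I\otimes\ket{+_A}),\qquad P=I-\proj{+_Q},
\]
\[
w=\bra{+_Q}\tau_+\ket{+_Q},\qquad f_q=\bra qP\tau_+P\ket q,\qquad p_q=\sum_{a\in A}\bra{q,a}\tau\ket{q,a}.
\]
The next outcome is good with probability $w/2$, bad with probability $\sum_qf_q/2$, and a pair with cell $q$ with probability $p_q/2$.

The operator $\tau_+$ is positive semidefinite, and $\bra q\tau_+\ket q\le p_q$. Apply the triangle inequality for the seminorm $\bra h\tau_+\ket h^{1/2}$ to the identity $|Q|^{-1/2}\ket{+_Q}=\ket q-P\ket q$. This gives $\sqrt{w/|Q|}\le\sqrt{p_q}+\sqrt{f_q}$, and hence
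\begin{equation}\label{eq:uniform}
\frac{p_q+f_q}{2}\ge\frac{w}{4|Q|}\qquad\text{for every }q\in Q .
\end{equation}

Now define a \emph{modified process} that generates $R$ outcomes. After each sequence of earlier outcomes it uses the probabilities above, except that it never outputs bad. Instead it adds $f_q/2$ to the probability of the pair $(q,\mathbf 0)$, for every $q$. Each sequence without a bad outcome is at least as likely in the modified process as in the true one. Define Bob's modified process in the same way. The test rejects whenever there is a bad outcome, so $\tr(M\sigma)$ is at most the probability that the two independent modified processes are accepted.

By~\eqref{eq:uniform}, a step of the modified process can be sampled as follows. With probability $3w/4$, declare the step \emph{marked}. A marked step reads the next coin from a fixed sequence of independent coins, each showing heads with probability $1/3$. On tails it outputs good. On heads the step is called \emph{fresh}: it draws $q$ uniformly from $Q$, and then draws $a$ from the conditional distribution given $q$ in the modified process. An unmarked step draws from the remaining probability mass, which is nonnegative by~\eqref{eq:uniform} and gives no weight to good.

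Suppose that a player has at least $R_0$ good outcomes but fewer than $m$ fresh steps. Then the first $R_0$ coins were all read, and fewer than $R_0/6$ of them showed heads. This has probability at most $e^{-R_0/24}$.

Finally, we give a strategy for the list game. On receiving $u$, Alice runs her modified process with private randomness, using $u_1,\dots,u_m$ as the cells of its first $m$ fresh steps. Each $u_i$ is uniform and independent of everything that precedes its use, so the process has the correct distribution. Her answer to $u_i$ is the element of $A$ drawn with it, or $\mathbf 0$ if $u_i$ is never used. Bob does the same with $v$. If the two outcome sequences are accepted and each has at least $m$ fresh steps, then the players win. The lemma follows.
\end{proof}

Two random lists of length $m$ contain about $m^2/n$ pairs from $E$, and the players do not know where these pairs are. This leads to the following bound, which we prove in the appendix.

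\begin{lemma}\label{lem:birthday}
There are constants $c_1,C_1,\eta_0>0$ such that, for a no-instance and $m\le\eta_0|Q|$, we have $\omega_m\le C_1e^{-c_1m^2/n}$.
\end{lemma}

We now put the pieces together.

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
The algorithm fills in a $d^2\times d^2$ matrix $\rho$ according to~\eqref{eq:entries}, taking each probability from the distribution $\nu_S$ of Lemma~\ref{lem:zk}. If some call finds that $\mcE$ has no valid assignment, it reports that the formula is unsatisfiable. It then checks, in exact arithmetic, that $\rho$ is a density matrix and that $\tr(M\rho)\ge1-3/\sqrt n$. If a check fails it reports that the formula is unsatisfiable, and otherwise it outputs $\rho$. The entries are rationals of $O(R\log n)$ bits, and the running time is $\poly(d)=2^{O(R\log n)}$.

If the formula is satisfiable, then $\rho=\rho^\xi$ for any valid $\xi$. So $\rho$ is a separable state, and it passes the checks by Lemma~\ref{lem:complete}. Hence every report of unsatisfiability is correct, and the first claim holds.

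For a no-instance, any output has $\tr(M\rho)\ge1-3/\sqrt n$, since this was checked. The length $m$ in Lemma~\ref{lem:sound} is $\Theta(R)=o(n)$, so Lemma~\ref{lem:birthday} applies. Every separable $\sigma$ then satisfies
\[
\tr(M\sigma)\le C_1e^{-c_1m^2/n}+2e^{-R_0/24}\le Ce^{-cR^2/n},
\]
where the last step uses $R^2/n\le R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:reduction} with $\theta=2/3$ and $R=\lceil K\sqrt n\rceil$, where the integer $K$ is chosen so that $Ce^{-cK^2}\le\delta/2$. For large $n$, a yes-instance gives a state of the first kind in the theorem. A no-instance is either recognized by the reduction or gives a state of the second kind.

We have $\log d=\Theta(\sqrt n\log n)$ and $\log\log d=\Theta(\log n)$. Take $b=\kappa+2$. An algorithm as in the theorem, run after the reduction, would solve Gap-3SAT in time
\[
2^{O(\sqrt n\log n)}+2^{O(n\log^2n/\log^bn)}=2^{O(n/\log^\kappa n)} .
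\]
This contradicts Theorem~\ref{thm:pcp}.
\end{proof}

\begin{remark}
For the trace distance, Theorem~\ref{thm:main} excludes polynomial time but does not determine the complexity. It remains open where the truth lies between our lower bound and the upper bound $\exp(\widetilde O(\sqrt d))$ of~\cite{JWX}. A substantially better lower bound would need tests that are not one-way LOCC, because of the algorithm of~\cite{BCY}.
\end{remark}

\section{Approximating Entanglement Measures}

We bound all five measures from below by a single quantity. For a measurement $\mathcal M$, let $\mathcal M(\rho)$ be the distribution of its outcome on $\rho$, and let $D$ denote relative entropy. Define
\[
E_{\to}(\rho)=\inf_{\sigma\text{ separable}}\ \sup_{\mathcal M\text{ one-way LOCC}}D\big(\mathcal M(\rho)\,\big\|\,\mathcal M(\sigma)\big).
\]
In the next theorem, the bound on $E_R^\infty$ is due to Piani, the lower bound on $E_{sq}$ to Li and Winter, and the upper bound on $E_{sq}$ to Christandl and Winter.

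\begin{theorem}[\cite{Pia,LW,CW}]\label{thm:order}
Every bipartite state $\rho$ satisfies
\[
E_R(\rho)\ge E_R^\infty(\rho)\ge E_\to(\rho)
\qquad\text{and}\qquad
E_F(\rho)\ge E_C(\rho)\ge E_{sq}(\rho)\ge\tfrac12E_\to(\rho).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:measures}]
Choose a rational $\theta$ with $1/(1+\epsilon)<\theta<1/(1+\epsilon')$, and apply Lemma~\ref{lem:reduction} with $R=\lfloor n^\theta\rfloor$. Then $\log d=\Theta(n^\theta\log n)$. A yes-instance gives a separable state.

Let $\rho$ be the output for a no-instance. The measurement $\{M,I-M\}$ is local, and hence one-way LOCC. The relative entropy between two-outcome distributions $(p,1-p)$ and $(p',1-p')$ is at least $p\log(1/p')-1$. Therefore
\[
E_\to(\rho)\ge\Big(1-\frac3{\sqrt n}\Big)\log\frac{e^{cR^2/n}}{C}-1=\Omega(n^{2\theta-1}).
\]
Since $\theta(1+\epsilon)>1$, we have $2\theta-1>\theta(1-\epsilon)$. So for large $n$ this bound exceeds $2(\log d)^{1-\epsilon}$. By Theorem~\ref{thm:order}, all five measures of $\rho$ are at least $(\log d)^{1-\epsilon}$.

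Since $\theta(1+\epsilon')<1$, both $\log d$ and $(\log d)^{1+\epsilon'}$ are $O(n/\log^\kappa n)$. An algorithm as in the theorem would thus contradict Theorem~\ref{thm:pcp}.
\end{proof}

\begin{remark}
The exponent in Theorem~\ref{thm:measures} matches the algorithm of~\cite{BCY}. That algorithm searches for a symmetric extension of $\rho$ to $k$ copies of Bob's system, using a semidefinite program of size $d^{O(k)}$. Separable states have such extensions, and by monogamy a state that has one satisfies $E_{sq}\le(\log d)/k$. Taking $k=\Theta((\log d)^\epsilon)$ solves the problem in the theorem in time $\exp(O((\log d)^{1+\epsilon}))$.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{ABDFS} S. Aaronson, S. Beigi, A. Drucker, B. Fefferman and P. Shor. The power of unentanglement. \emph{Theory of Computing} 5, 2009.
\bibitem{AIM} S. Aaronson, R. Impagliazzo and D. Moshkovitz. AM with multiple Merlins. \emph{CCC}, 2014.
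\bibitem{BK} U. Bhaskar and G. Kumar. The complexity of partial function extension for coverage functions. \emph{APPROX/RANDOM}, 2019. arXiv:1907.07230.
\bibitem{BCY} F. Brand\~ao, M. Christandl and J. Yard. A quasipolynomial-time algorithm for the quantum separability problem. \emph{STOC}, 2011. See also: Faithful squashed entanglement. \emph{Comm. Math. Phys.} 306, 2011, and its erratum, 2012.
\bibitem{BG} A. Broadbent and A. B. Grilo. QMA-hardness of consistency of local density matrices with applications to quantum zero-knowledge. \emph{SIAM J. Comput.} 51, 2022.
\bibitem{CD} J. Chen and A. Drucker. Short multi-prover quantum proofs for SAT without entangled measurements. arXiv:1011.0716, 2010.
\bibitem{CW} M. Christandl and A. Winter. ``Squashed entanglement'': an additive entanglement measure. \emph{J. Math. Phys.} 45, 2004.
\bibitem{Din} I. Dinur. The PCP theorem by gap amplification. \emph{J. ACM} 54, 2007.
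\bibitem{DFKNS} C. Dwork, U. Feige, J. Kilian, M. Naor and S. Safra. Low communication 2-prover zero-knowledge proofs for NP. \emph{CRYPTO}, 1992.
\bibitem{FK} U. Feige and J. Kilian. Zero knowledge and the chromatic number. \emph{J. Comput. Syst. Sci.} 57, 1998.
\bibitem{Gha} S. Gharibian. Strong NP-hardness of the quantum separability problem. \emph{Quantum Inf. Comput.} 10, 2010.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{GOS} T. Gur, J. O'Connor and N. Spooner. A zero-knowledge PCP theorem. \emph{STOC}, 2025.
\bibitem{Gur} L. Gurvits. Classical deterministic complexity of Edmonds' problem and quantum entanglement. \emph{STOC}, 2003.
\bibitem{GHMW} G. Gutoski, P. Hayden, K. Milner and M. M. Wilde. Quantum interactive proofs and the complexity of separability testing. \emph{Theory of Computing} 11, 2015.
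\bibitem{HM} A. W. Harrow and A. Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{J. ACM} 60, 2013.
\bibitem{HNW} A. W. Harrow, A. Natarajan and X. Wu. Limitations of semidefinite programs for separable states and entangled games. \emph{Comm. Math. Phys.} 366, 2019.
\bibitem{Hua} Y. Huang. Computing quantum discord is NP-complete. \emph{New J. Phys.} 16, 2014.
\bibitem{IPZ} R. Impagliazzo, R. Paturi and F. Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.} 63, 2001.
\bibitem{JWX} F. G. Jeronimo, P. Wu and H. Xu. Optimal quantum de Finetti theorems via argmax rounding. arXiv:2608.02590, 2026.
\bibitem{Kil} J. Kilian. Founding cryptography on oblivious transfer. \emph{STOC}, 1988.
\bibitem{KPT} J. Kilian, E. Petrank and G. Tardos. Probabilistically checkable proofs with zero knowledge. \emph{STOC}, 1997.
\bibitem{LW} K. Li and A. Winter. Relative entropy and squashed entanglement. \emph{Comm. Math. Phys.} 326, 2014.
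\bibitem{MR} P. Manurangsi and P. Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. \emph{ICALP}, 2017.
\bibitem{NZ} A. Natarajan and T. Zhang. Quantum free games. \emph{STOC}, 2023.
\bibitem{PY} C. H. Papadimitriou and M. Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.} 43, 1991.
\bibitem{PF} I. Park and C. Fan. Zero knowledge for free up to linear query bounds: quasilinear-size constant-query zero-knowledge PCPs. arXiv:2610.29066, 2026.
\bibitem{Pia} M. Piani. Relative entropy of entanglement and restricted measurements. \emph{Phys. Rev. Lett.} 103, 2009.
\bibitem{Raz} R. Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27, 1998.
\end{thebibliography}

\appendix
\section{Appendix}

\subsection*{Proof of Lemma~\ref{lem:birthday}}

By Lemma~\ref{lem:cell} and Theorem~\ref{thm:raz}, there is a constant $c_0>0$ such that the $k$-fold repetition of the cell game has value at most $e^{-c_0k}$. Fix $0<\eta<1/8$ with $1-4\eta\ge e^{-c_0/2}$, and put $\eta_0=\eta/(2\Delta^3)$. Write
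\[
N=|Q|,\qquad p=|E|/N^2,\qquad \mu=m^2p .
\]
Then $1\le pN\le\Delta$, so $\mu=\Theta(m^2/n)$. Since $m\le\eta_0N$, we also have $\mu\le m$.

For lists $u,v\in Q^m$, let $H(u,v)$ be the bipartite graph on two copies of $\{1,\dots,m\}$ that joins $i$ to $j$ when $(u_i,v_j)\in E$. Call $(u,v)$ \emph{typical} if $H(u,v)$ has a matching of size at least $(1-3\eta)\mu$.

We first show that uniformly random lists are typical except with probability $2e^{-\Omega(\mu)}$. Let $\Gamma(q)$ be the set of neighbours of $q$ in $E$. Reveal $u_1,\dots,u_m$ in order, and call $i$ \emph{new} if $\Gamma(u_i)$ is disjoint from $\Gamma(u_1),\dots,\Gamma(u_{i-1})$. Given the earlier entries, $i$ fails to be new with probability at most $m\Delta^2/N$. Let $X_i=|\Gamma(u_i)|$ if $i$ is new, and $X_i=0$ otherwise. Then $0\le X_i\le\Delta$, and
\[
\E[X_i\mid u_1,\dots,u_{i-1}]\ge pN-m\Delta^3/N\ge(1-\eta/2)\,pN .
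\]
By Azuma's inequality, $\sum_iX_i\ge(1-\eta)mpN$ except with probability $e^{-\Omega(m)}$.

Fix a list $u$ for which this holds, and reveal $v_1,\dots,v_m$ in order. Match $j$ to $i$ if $i$ is new, $i$ is not yet matched, and $v_j\in\Gamma(u_i)$. The sets $\Gamma(u_i)$ for new $i$ are disjoint. So, as long as fewer than $\mu$ matches have been made, the next $j$ is matched with probability at least
\[
\frac{(1-\eta)mpN-\Delta\mu}{N}=mp\Big(1-\eta-\frac{\Delta m}{N}\Big)\ge(1-2\eta)\,mp .
\]
The number of matches therefore stochastically dominates the minimum of $\mu$ and a binomial variable with mean $(1-2\eta)\mu$. By the Chernoff bound, it is at least $(1-3\eta)\mu$ except with probability $e^{-\Omega(\mu)}$. This proves the claim about typical lists.

Next let $k=\lfloor\eta\mu\rfloor$, and consider the following \emph{planted} distribution on $(u,v)$. Choose a uniformly random sequence of distinct positions $i_1,\dots,i_k$, and independently another such sequence $j_1,\dots,j_k$. Let the pairs $(u_{i_l},v_{j_l})$ be independent uniform elements of $E$, and let all other entries be independent and uniform in $Q$.

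Any strategy for the list game wins with probability at most $e^{-c_0k}$ under the planted distribution. Indeed, players of the $k$-fold cell game can choose the positions with shared randomness, place their questions there, and fill in the other entries privately. If they win the list game on these lists, then their answers at the chosen positions win all $k$ cell games.

It remains to compare the two distributions. Let $Z(u,v)$ be the number of sequences of $k$ disjoint edges in $H(u,v)$. The density of the planted distribution with respect to the uniform one is
\[
\frac{Z(u,v)}{\big(m(m-1)\cdots(m-k+1)\big)^2\,p^k}\ \ge\ \frac{Z(u,v)}{\mu^k}.
\]
If $(u,v)$ is typical, then choosing the edges from its matching gives $Z(u,v)\ge((1-4\eta)\mu)^k$. The density is then at least $(1-4\eta)^k\ge e^{-c_0k/2}$. Hence, on uniformly random lists, every strategy wins with probability at most
\[
\Pr[(u,v)\text{ is not typical}]+e^{c_0k/2}\,e^{-c_0k}\ \le\ 2e^{-\Omega(\mu)}+e^{-c_0k/2}.
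\]
Since $k>\eta\mu-1$ and $\mu=\Theta(m^2/n)$, this is at most $C_1e^{-c_1m^2/n}$ for suitable constants $c_1,C_1>0$. \qed

\end{document}
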